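\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Li}{\operatorname{Li}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\title[A Roth-type inequality for periods]{A Roth-type inequality for periods in positive characteristic}
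\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every transcendental period of an Anderson $t$-motive over $\overline{\FF_q(\theta)}$ is an $S$-number in Mahler's classification. This follows from a lower bound for forms of degree $d$ at an arbitrary tuple of periods lying on a variety of dimension $s$ and degree $\delta$. The exponent of the height is $\delta d^s(1+Q+\cdots+Q^s)+\varepsilon$, where $Q$ is the cardinality of the residue field of a local field over which the motive is trivialized. It depends on the motive in no other way. The main ingredient is an asymptotic self-similarity of the successive minima attached to a tuple of periods. As an application, every irrational element of the field generated by Thakur's multiple zeta values has irrationality exponent at most $q+1$.
\end{abstract}

\maketitle
\tableofcontents

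\section{Introduction}

This paper is about how small a non-zero polynomial expression in periods of $t$-motives can be. These periods include the periods and logarithms of Drinfeld modules and the multiple zeta values of Thakur. Their algebraic relations are governed by the theorems of Anderson, Brownawell and Papanikolas \cite{ABP} and of Papanikolas \cite{PAP}, which are qualitative. To explain what should be asked of a quantitative theory we first recall the situation over the complex numbers.

The statements of our theorems begin in \S\ref{results}.

\subsubsection*{The classical setting}
For $\xi\in\CC$ and $d\geq1$, let $w_d(\xi)$ be the supremum of the real numbers $\omega$ such that
\begin{equation}\label{def-wd}
0<|P(\xi)|\leq|P|^{-\omega}
\end{equation}
for infinitely many $P\in\ZZ[X]$ of degree at most $d$. Here $|P|$ is the largest absolute value of a coefficient of $P$. For real irrational $\xi$, the number $w_1(\xi)+1$ is the {\em irrationality exponent}. It equals $2$ if $\xi$ is algebraic, by Roth's theorem. Mahler calls a transcendental number $\xi$ an {\em $S$-number} if $w_d(\xi)=O(d)$, a {\em $U$-number} if some $w_d(\xi)$ is infinite, and a {\em $T$-number} otherwise. Almost all numbers are $S$-numbers, and Liouville numbers are $U$-numbers.

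One expects all transcendental periods, in the sense of Kontsevich and Zagier \cite{KZ}, to be $S$-numbers; see the questions raised by Waldschmidt in \cite{WAL}. Adamczewski and Faverjon \cite{AF1,AF2} state the same conjecture for values of $E$-functions and of Mahler functions, and prove that these values are not $U$-numbers. Their bounds have the form $w_d(\xi)\leq Cd^{\tau}$, where $\tau$ is the transcendence degree of a whole linear system in which the function occurs and $C$ depends on that system. For Mahler equations of order one the conjecture is a theorem of Galochkin (see \cite{AF2}).

\subsubsection*{The function field setting}
Let $\FF_q$ be a finite field of characteristic $p$. We put $A=\FF_q[\theta]$, $K=\FF_q(\theta)$ and $K_\infty=\FF_q((\theta^{-1}))$, with $|\theta|=q$. We write $\CC_\infty$ for the completion of an algebraic closure of $K_\infty$, and $\Kbar$ for the algebraic closure of $K$ in $\CC_\infty$. Replacing $\ZZ$ with $A$ in (\ref{def-wd}) defines $w_d(\xi)$ and the classes $S,T,U$ for $\xi\in\CC_\infty$. This classification goes back to Bundschuh \cite{BUN}; see also Bell and Bugeaud \cite{BB}.

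Roth's theorem is false here. Mahler \cite{MAH2} observed that if $Q$ is a power of $q$, the algebraic series
\begin{equation}\label{mahler-series}
\sum_{k\geq0}\theta^{-Q^k}
\end{equation}
has irrationality exponent $Q$.

\subsubsection*{Periods of $t$-motives}
Let $\TT\subset\CC_\infty[[t]]$ be the ring of series converging for $|t|\leq1$. For $f=\sum_if_it^i$ and $j\in\ZZ$ we write $f^{(j)}=\sum_if_i^{q^j}t^i$. By a {\em $t$-motive} we mean a pair of matrices
\begin{equation}\label{def-motive}
\Phi\in\Kbar[t]^{r\times r},\quad\Psi\in\GL_r(\TT),\quad\text{with}\quad\Psi^{(-1)}=\Phi\Psi,
\end{equation}
such that $\det\Phi$ has no zero other than $\theta$. Every rigid analytically trivial Anderson $t$-motive over $\Kbar$ is described by such a pair \cite{AND,ABP,PAP}. The entries of $\Psi$ are entire functions. A {\em period} is an element of the field generated over $\Kbar$ by the entries of $\Psi(\theta)$, for some $t$-motive. Block diagonal sums show that the periods form a field. It contains the periods, the quasi-periods and the logarithms of algebraic points of Drinfeld modules over $\Kbar$ \cite{CP}, as well as the multiple zeta values \cite{AT2}.

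\subsubsection*{Known measures}
Quantitative results exist for particular families. Ch\'erif and de Mathan \cite{CDM} gave irrationality measures for some Carlitz zeta values. Bosser \cite{BOS} gave lower bounds for linear forms in Drinfeld logarithms. Becker \cite{BEC} obtained transcendence measures by Mahler's method in arbitrary characteristic. Denis \cite{DEN} discovered that this method applies to the Carlitz period, to Carlitz logarithms and to zeta values, when Frobenius is read as a substitution $Z\mapsto Z^q$. His idea was developed in \cite{PEL,FER,EST}, and we use it in \S\ref{section-sequences}. We know of no earlier result that places the periods of a general $t$-motive, or all multiple zeta values, in one of Mahler's classes.

\subsubsection*{The splitting field at infinity}
Our bounds involve one invariant of a $t$-motive. Let $L\subset\Kbar$ be a finite extension of $K$, let $w$ be its place induced by $|\cdot|$, and let $L_w\subset\CC_\infty$ be the completion. We say that (\ref{def-motive}) is {\em defined over $L$} if $\Phi^{(1)}$ has entries in $L[t]$. The Taylor coefficients of $\Psi$ then generate a finite Galois extension of $L_w$ (Lemma \ref{splitting}), which we call the {\em splitting field}.

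Given a finite Galois extension $F/L_w$, let $\cP(L,F)\subset F$ be the field generated over $L$ by the entries of $\Psi(\theta)$, for all $t$-motives defined over $L$ with splitting field contained in $F$. Every finite set of periods lies in such a field. We set
$$Q:=\text{the cardinality of the residue field of }F.$$
We normalize the absolute values $|\cdot|_v$ of $L$ so that the product formula holds and $|\cdot|_w=|\cdot|$. The height of a non-zero polynomial $P$ over $L$ is $H(P)=\prod_v|P|_v$.

\subsection{Results}\label{results}

\subsubsection*{A lower bound with a universal exponent}
Our main result is proved in \S\ref{proof-AB}.

\medskip

\noindent{\bf Theorem A.} {\em Let $\xi=(\xi_0,\ldots,\xi_n)$ be a non-zero tuple of elements of $\cP(L,F)$. Let $V\subset\PP^n_L$ be an irreducible subvariety of dimension $s$ and degree $\delta$ containing the point $\xi$. For every $d\geq1$ and $\varepsilon>0$ there is $c>0$ such that every form $P\in L[X_0,\ldots,X_n]$ of degree $d$ with $P(\xi)\neq0$ satisfies
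$$\frac{|P(\xi)|}{|P|}\geq c\,H(P)^{-\delta d^s(1+Q+\cdots+Q^s)-\varepsilon}.$$}

\medskip

We may take for $V$ the Zariski closure of $\xi$. Then $s$ is the transcendence degree of the chosen point, however large the motives needed to produce it, and the box principle shows that the order of growth $d^s$ cannot be lowered. The exponent does not involve the ranks, weights or heights of the motives. The constant $c$ depends on all the data, including $d$, and we do not compute it.

For $s=0$ the exponent is that of Liouville's inequality. For $d=\delta=1$ it is $1+Q+\cdots+Q^s$, and the formal substitution $Q=1$ gives the exponent $s+1$ of the theorems of Roth and Schmidt. The series (\ref{mahler-series}) shows that $Q$ cannot be removed.

\subsubsection*{Mahler's classification}
The case $V=\PP^1$ settles the function field form of the problem recalled above.

\medskip

\noindent{\bf Theorem B.} {\em Every transcendental period is an $S$-number. More precisely, if $\xi\in\cP(L,F)$, then
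$$w_d(\xi)\leq\frac{[L:K]}{[L_w:K_\infty]}\,(Q+1)\,d-1,\quad d\geq1.$$}

\medskip

In particular no Liouville series, such as $\sum_k\theta^{-k!}$, is a period.

\subsubsection*{Application to multiple zeta values}
Put $l_i=(\theta-\theta^q)\cdots(\theta-\theta^{q^i})$, with $l_0=1$. For positive integers $n_1,\ldots,n_r$, Thakur's multiple zeta value \cite{THA} and the Carlitz multiple polylogarithm \cite{CHA} are
$$\zeta_A(n_1,\ldots,n_r)=\sum\frac{1}{a_1^{n_1}\cdots a_r^{n_r}},\qquad
\Li_{n_1,\ldots,n_r}(\alpha_1,\ldots,\alpha_r)=\sum_{i_1>\cdots>i_r\geq0}\frac{\alpha_1^{q^{i_1}}\cdots\alpha_r^{q^{i_r}}}{l_{i_1}^{n_1}\cdots l_{i_r}^{n_r}}.$$
The first sum is over monic $a_1,\ldots,a_r\in A$ of strictly decreasing degrees. Let $\cZ$ be the field generated over $K$ by the Carlitz period $\widetilde\pi$, by all multiple zeta values, and by the values of all multiple polylogarithms at points with $\alpha_j\in K$ and $|\alpha_j|<|\theta|^{n_jq/(q-1)}$. For this whole field we can take $L=K$ and $Q=q$ (Proposition \ref{mzv-field}).

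\medskip

\noindent{\bf Theorem C.} {\em Let $\xi_1,\ldots,\xi_s\in\cZ$, $d\geq1$ and $\varepsilon>0$. There is $c>0$ such that for every $P\in A[X_1,\ldots,X_s]$ of degree at most $d$, either $P(\xi_1,\ldots,\xi_s)=0$ or
$$|P(\xi_1,\ldots,\xi_s)|\geq c\,|P|^{1-d^s(1+q+\cdots+q^s)-\varepsilon}.$$
In particular every multiple zeta value, of any weight and depth, is an $S$-number with $w_d\leq(q+1)d-1$, and has irrationality exponent at most $q+1$.}

\medskip

In \S\ref{sharpness} we show that for $d=1$ and every $s$, the constant $1+q+\cdots+q^s$ cannot be replaced by anything smaller than $q^s$. For $q>3$ we also construct a transcendental period with $L=K$ and $Q=q$ whose irrationality exponent is exactly $q+1$. Corollary \ref{algebraic} gives a bound for algebraic series which is independent of their degree.

\subsection{The viewpoint of geometry of numbers}\label{viewpoint}
Theorem A comes from a symmetry, which we state in the language of the parametric geometry of numbers of Schmidt and Summerer \cite{SS} (see \cite{RW} for function fields). Let $\xi\in\cP(L,F)^{n\times1}$ be non-zero. For $x\geq0$ and non-zero $u\in L^{1\times n}$, put
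\begin{equation}\label{def-hx}
h_x(u):=\sum_{v\neq w}\log|u|_v+\max\big\{\log|u|,\;x+\log|u\xi|\big\}.
\end{equation}
Let $\lambda_i(x)$ be the infimum of the numbers $\lambda$ such that $h_x(u)\leq\lambda$ has $i$ linearly independent solutions. The next result is contained in Theorem \ref{self-similar}.

\medskip

\noindent{\bf Theorem D.} {\em There are Lipschitz functions $\ell_1,\ldots,\ell_n$ on $[0,\infty)$ such that
$$\ell_i(Qx)=Q\,\ell_i(x)\quad\text{for all }x,\qquad\lambda_i(x)=\ell_i(x)+o(x)\quad\text{as }x\to\infty.$$}

\medskip

Thus approximations of a given quality, if they occur at arbitrarily large scales, recur at every large step of a geometric progression of ratio $Q$. Such a regular sequence of approximations cannot be too good. We quantify this in \S\ref{section-elimination} by the elimination method of Nesterenko and Philippon \cite{NES,PHI}.

The proof of Theorem D starts from the ordered product
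$$\Psi=\Phi^{(1)}\Phi^{(2)}\cdots\Phi^{(j)}\Psi^{(j)}.$$
At $t=\theta$ and for $q^j=Q^k$, the last factor is the value of a fixed matrix of Laurent series at a point depending on $k$. The product of the other factors is algebraic and moves with $k$. We treat its entries as parameters, solve a Hermite--Pad\'e problem over the field they generate, and specialize. For Mahler functions of order one, specializing Pad\'e approximants along an orbit is a familiar way to estimate irrationality exponents \cite{AR,BAD}. Here the parameters allow us to keep only the chosen periods and to ignore the rest of $\Psi(\theta)$. Their cost is negligible: at order of approximation $M$ they occur with degree $O(\sqrt M)$.

\section{Some background}

We fix our notation and then collect what we need about trivializations and Chow forms.

\subsection{Main notations and conventions}
The fields $L$ and $F$ are fixed until the end of \S\ref{section-elimination}.
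\begin{itemize}
\item[-] $Q=q^e$, and $z$ is a uniformizer of $F$, so that $F=\FF_Q((z))$.
\item[-] $y\in L$ is a non-constant function whose only pole is $w$. It exists by the Riemann--Roch theorem. If $L=K$ we take $y=\theta$.
\item[-] Logarithms are taken in base $|y|$, and $\log^+=\max\{0,\log\}$. The choice of base does not affect Theorem D.
\item[-] For a matrix or a polynomial $u$, $|u|_v$ is the maximum of the $v$-adic absolute values of its coefficients.
\item[-] $h(u)=\sum_v\log|u|_v$ for $u\neq0$, and $h^+(u)=\sum_v\log^+|u|_v$. Both are non-negative.
\item[-] Two sequences indexed by $k$ are identified if they agree for all large $k$.
\item[-] A Laurent series in $Z$ (resp. in $Y^{-1}$) over a subfield of $\CC_\infty$ is {\em convergent} if it converges for all small $|Z|>0$ (resp. all large $|Y|$).
\end{itemize}

\subsection{Trivializations}
Let $(\Phi,\Psi)$ be a $t$-motive. By \cite[Proposition 3.1.3]{ABP}, the entries of $\Psi$ are entire, and their Taylor coefficients lie in $\Kbar$ and generate a finite extension of $K_\infty$.

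\begin{Lemma}\label{splitting}
If $(\Phi,\Psi)$ is defined over $L$, its splitting field is Galois over $L_w$. Moreover $\Psi^{(j)}(\theta)$ is invertible for all large $j$.
\end{Lemma}

\begin{proof}
Write $\Psi=\sum_i\Psi_it^i$ and $\Phi^{(1)}=\sum_j\Theta_jt^j$. The equation
$$\Psi_i-\Theta_0\Psi_i^{(1)}=\sum_{1\leq j\leq i}\Theta_j\Psi_{i-j}^{(1)}$$
has the identity as its Jacobian matrix with respect to the entries of $\Psi_i$. By induction these entries are separable over $L$. If $\sigma$ is an $L_w$-automorphism of the separable closure of $L_w$, then $\sigma\Psi$ has entries in $\TT$ and satisfies the same equation as $\Psi$. Hence $\Psi^{-1}\sigma\Psi$ is invariant under twisting and has entries in $\FF_q[t]$. So $\sigma$ preserves the splitting field.

The entire function $\det\Psi$ has no zero with $|t|\leq1$, hence none in a slightly larger disk. The last assertion follows from $\det\Psi^{(j)}(\theta)=\big(\det\Psi(\theta^{q^{-j}})\big)^{q^j}$.
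\end{proof}

\subsection{Chow forms}\label{chow}
Let $L'\subset\CC_\infty$ be the perfect closure of $L$. Each $|\cdot|_v$ extends uniquely to $L'$ and the product formula remains true, so $h$ is defined over $L'$.

Let $W\subset\PP^n_{L'}$ be an irreducible variety of dimension $r-1\geq0$ and degree $D$. Let $u_1,\ldots,u_r$ be linear forms with indeterminate coefficients $u_{ij}$, $0\leq j\leq n$. The {\em Chow form} $\fF\in L'[u_1,\ldots,u_r]$ of $W$ is the irreducible polynomial, unique up to a scalar, which vanishes exactly when $u_1,\ldots,u_r$ have a common zero on $W$. We use the following classical properties; see \cite{PHI,NES}, and \cite[\S1]{DKS} for arbitrary ground fields.
\begin{enumerate}
\item[(C1)] $\fF$ is unchanged when a multiple of $u_r$ is added to $u_i$, for $i<r$.
\item[(C2)] Over an algebraic closure of $L'(u_1,\ldots,u_{r-1})$ we have $\fF=a\prod_{j=1}^Du_r(\alpha_j)$, where $a$ is a non-zero scalar and the $\alpha_j$ are coordinate vectors of points of $W$.
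\item[(C3)] Let $P$ be a form of degree $d$ over $L'$ which does not vanish identically on $W$. Then
$$\operatorname{Res}(\fF,P):=a^d\prod_{j=1}^DP(\alpha_j)$$
is a non-zero element of $L'[u_1,\ldots,u_{r-1}]$. If $r\geq2$, it is a product of Chow forms of irreducible varieties of dimension $r-2$, possibly repeated, whose degrees add up to $dD$.
\end{enumerate}
Note that $\operatorname{Res}(\fF,P)$ does not depend on the scaling of the vectors $\alpha_j$.

\section{Frobenius sequences and expansions of periods}\label{section-sequences}

The goal of this section is Proposition \ref{expansion}, which writes a period in terms of fixed Laurent series and moving algebraic coefficients. We first describe the field in which these coefficients lie.

\subsection{The field $\cS$}

\begin{Definition}
A sequence $(a_k)$ in $\CC_\infty$ is {\em analytic} if $a_k=G(z^{Q^k})$ for all large $k$, with $G\in\CC_\infty((Z))$ convergent. We denote by $\cS$ the set of analytic sequences with $a_k\in L$ and $h^+(a_k)=O(Q^k)$.
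\end{Definition}

If $G\neq0$, its leading term dominates near $0$. So for every non-zero analytic sequence there are real numbers $\gamma,\gamma'$ with
\begin{equation}\label{exact-size}
\log|a_k|=\gamma Q^k+\gamma'\quad\text{for all large }k.
\end{equation}
In particular $a_k\neq0$ for all large $k$. Since the convergent Laurent series form a field, so do the analytic sequences. As $h^+(a^{-1})=h^+(a)$, the set $\cS$ is a subfield. It contains $L$ as the constant sequences.

\begin{Lemma}\label{twist-expansion}
Let $\FF\subset\FF_Q$ be a field containing $\FF_q$, let $\varpi\in F$ with $0<|\varpi|<1$, and let $f\in\FF((\varpi))[[t]]$ be entire. There is a convergent $G\in\FF[\theta]((Z))$ such that $f^{(ek)}(\theta)=G(\varpi^{Q^k})$ for all large $k$.
\end{Lemma}

\begin{proof}
Write $f=\sum_{i,j}c_{ij}\varpi^jt^i$ with $c_{ij}\in\FF$. Since $f$ converges at $t=\varpi^{-1}$, there is $j_0$ such that $c_{ij}=0$ unless $i\leq j+j_0$. The double series $G=\sum_{i,j}c_{ij}\theta^iZ^j$ therefore belongs to $\FF[\theta]((Z))$ and converges for $0<|Z|<|\theta|^{-1}$. The formula follows from $c_{ij}^Q=c_{ij}$.
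\end{proof}

For instance $(\alpha^{Q^k})$ is analytic for every $\alpha\in F$, and $(y^{Q^k})\in\cS$.

\begin{Lemma}\label{product}
Let $(\Phi,\Psi)$ be defined over $L$, with splitting field contained in $F$. Put $\Pi_k=\big(\Phi^{(1)}\Phi^{(2)}\cdots\Phi^{(ek)}\big)(\theta)$. Then
\begin{equation}\label{factorization}
\Psi(\theta)=\Pi_k\,\Psi^{(ek)}(\theta),
\end{equation}
and the entries of the sequence $(\Pi_k)$ belong to $\cS$.
\end{Lemma}

\begin{proof}
We get (\ref{factorization}) by iterating $\Psi=\Phi^{(1)}\Psi^{(1)}$. The matrix $\Pi_k$ has entries in $L$, and
$$h^+(\Pi_k)\leq\sum_{j=1}^{ek}h^+\big(\Phi^{(j)}(\theta)\big)=\sum_{j=1}^{ek}O(q^j)=O(Q^k).$$
The entries of $\Psi^{(ek)}(\theta)$ are analytic, by Lemma \ref{twist-expansion} with $\FF=\FF_Q$ and $\varpi=z$. By Lemma \ref{splitting} we can write $\Pi_k=\Psi(\theta)\Psi^{(ek)}(\theta)^{-1}$ for large $k$, so the entries of $\Pi_k$ are analytic too.
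\end{proof}

\subsection{Admissible numbers}

\begin{Definition}
An element $\xi\in L_w$ is {\em admissible} if there are finitely many $a_\iota\in\cS$ and convergent $f_\iota\in L((Y^{-1}))$ such that
$$\xi=\sum_\iota a_{\iota,k}\,f_\iota(y^{Q^k})\quad\text{for all large }k.$$
The admissible elements form an $L$-algebra, denoted by $\cA$.
\end{Definition}

By Krasner's lemma $F=L_w(\beta)$ for some $\beta$ whose minimal polynomial over $L_w$ has coefficients in $L$. Let $n_F=[F:L_w]$. Then
$$\cB:=\cA\oplus\cA\beta\oplus\cdots\oplus\cA\beta^{n_F-1}$$
is an $L$-subalgebra of $F$.

\begin{Proposition}\label{expansion}
The field $\cP(L,F)$ is contained in the fraction field of $\cB$.
\end{Proposition}

\begin{proof}
Let $(\Phi,\Psi)$ be as in Lemma \ref{product}. We show that the entries of $\Psi(\theta)$ lie in $\cB$.

The span of $L(\beta)$ over $\FF_q((y^{-1}))$ is finite dimensional, hence closed, and it is dense in $F$. So $F$ has a basis $(\gamma_i)$ over $\FF_q((y^{-1}))$ with $\gamma_i\in L(\beta)$. Write $\Psi=\sum_i\gamma_i\Psi_i$, where the $\Psi_i$ are matrices over $\FF_q((y^{-1}))[[t]]$. They are entire, because the coordinate maps are bounded. By (\ref{factorization}) and Lemma \ref{twist-expansion}, with $\FF=\FF_q$ and $\varpi=y^{-1}$,
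\begin{equation}\label{almost-admissible}
\Psi(\theta)=\sum_i\gamma_i^{Q^k}\,\Pi_k\,G_i(y^{Q^k})
\end{equation}
for large $k$, where the $G_i$ are matrices of convergent series in $A((Y^{-1}))$.

For $\gamma\in L(\beta)$, write $\gamma^{Q^k}=\sum_{j<n_F}m_{j,k}\beta^j$ with $m_{j,k}\in L$. Apply all $\sigma\in\operatorname{Gal}(F/L_w)$ and invert the Vandermonde matrix of the $\sigma\beta$. This expresses $m_{j,k}$ as a linear combination of the $(\sigma\gamma)^{Q^k}$, with coefficients in $\Kbar$ independent of $k$. Since $\sigma\gamma\in F\cap\Kbar$, the sequence $(m_{j,k})_k$ is analytic and has height $O(Q^k)$. So it belongs to $\cS$. Substituting in (\ref{almost-admissible}) and using Lemma \ref{product}, we see that the coordinates of the entries of $\Psi(\theta)$ in the basis $(\beta^j)$ of $F/L_w$ are admissible.
\end{proof}

\section{Successive minima}\label{section-minima}

In this section we prove Theorem D, and we deduce Proposition \ref{regular}, which produces regular sequences of good approximations. The main step is the construction in Proposition \ref{construction}.

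Fix a non-zero $\xi\in\cP(L,F)^{n\times1}$, and recall $h_x$ and $\lambda_i$ from \S\ref{viewpoint}. The functions $\lambda_i$ are non-negative and $1$-Lipschitz. By Proposition \ref{expansion}, a non-zero multiple of $\xi$ is a sum $\sum_{j<n_F}\beta^j\xi_{(j)}$ with $\xi_{(j)}\in\cA^{n\times1}$. Let $\Xi\in\cA^{n\times m}$ have as columns a maximal $L_w$-linearly independent subfamily of the $\xi_{(j)}$. Then $\Xi$ has rank $m$. Since all norms on $F$ over $L_w$ are equivalent, each of $|u\xi|$ and $|u\Xi|$ is bounded by a constant multiple of the other, for $u\in L^{1\times n}$. Hence, uniformly in $x$ and $u$,
\begin{equation}\label{hx-Xi}
h_x(u)=\sum_{v\neq w}\log|u|_v+\max\big\{\log|u|,\;x+\log|u\Xi|\big\}+O(1).
\end{equation}

\begin{Lemma}\label{hadamard}
We have $\lambda_1(x)+\cdots+\lambda_n(x)\geq mx-O(1)$.
\end{Lemma}

\begin{proof}
It suffices to bound $\sum_ih_x(u_i)$ from below, where $u_1,\ldots,u_n$ are the rows of any $U\in\GL_n(L)$. Complete $\Xi$ to $\Xi'\in\GL_n(L_w)$ with $n-m$ columns of the identity matrix. Expanding the determinant gives
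$$\log|\det(U\Xi')|\leq\sum_i\max\big\{\log|u_i|,\;x+\log|u_i\Xi|\big\}-mx.$$
For $v\neq w$ we have $\log|\det U|_v\leq\sum_i\log|u_i|_v$. Add these inequalities, and use the product formula and (\ref{hx-Xi}).
\end{proof}

\subsection{Hermite--Pad\'e approximation with parameters}

\begin{Proposition}\label{construction}
There is $C>0$ with the following property. For every integer $M\geq1$ there are integers $0\leq\Lambda_1\leq\cdots\leq\Lambda_n$ with
$$\Lambda_1+\cdots+\Lambda_n\leq mM+C,$$
and vectors $u_1,\ldots,u_n\in\cS^{1\times n}$, linearly independent over $\cS$, such that
\begin{equation}\label{upper}
h_{MQ^k}(u_{i,k})\leq\big(\Lambda_i+C\sqrt M\big)Q^k\quad\text{for }1\leq i\leq n\text{ and all large }k.
\end{equation}
\end{Proposition}

\begin{proof}
In this proof, implied constants are independent of $M$ unless we write $O_M$.

\smallskip

\noindent{\em Step 1: the field of parameters.} The entries of $\Xi$ are admissible, so that
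\begin{equation}\label{Xi-expansion}
\Xi=\sum_\iota f_\iota(y^{Q^k})\,a_{\iota,k}
\end{equation}
for large $k$, with finitely many $a_\iota\in\cS^{n\times m}$ and convergent $f_\iota\in L((Y^{-1}))$. The element $(y^{Q^k})$ of $\cS$ takes infinitely many values, so it is transcendental over $L$. We identify it with the indeterminate $Y$.

Let $\cF\subset\cS$ be the field generated over $L$ by $Y$ and the entries of the $a_\iota$. Complete $Y$ to a transcendence basis $Y,T_1,\ldots,T_l$ of $\cF/L$, where $l\geq0$. Put $R=L[T_1,\ldots,T_l]$ and let $\KK$ be its fraction field. Choose a basis $b_1,\ldots,b_\rho$ of $\cF$ over $\KK(Y)$, and use it to identify $\cF^{n}$ with $\KK(Y)^{n\rho}$ and $\cF^{m}$ with $\KK(Y)^{m\rho}$, all written as rows.

Choose a non-zero $\Delta\in R[Y]$ such that the matrix $B_\iota$ of each $\KK(Y)$-linear map $u\mapsto\Delta ua_\iota$ has entries in $R[Y]$. Set
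$$B:=\sum_\iota f_\iota(Y)B_\iota\in R((Y^{-1}))^{n\rho\times m\rho}.$$
Let $c\geq1$ be an integer bounding the degree in $Y$ and the total degree in $T=(T_1,\ldots,T_l)$ of the entries of $B$. None of these choices depends on $M$.

\smallskip

\noindent{\em Step 2: the integers $\Lambda_i$.} For $u\in\KK[Y]^{n\rho}$ let
$$\nu(u):=\deg_Y(u,Y^MuB)=\max\{\deg_Yu,\;M+\deg_Y(uB)\}.$$
We use a reduced basis in the sense of Mahler \cite{MAH1}. Choose a basis $\be_1,\ldots,\be_{n\rho}$ of $\KK[Y]^{n\rho}$ for which the sum of the non-negative integers $\mu_j=\nu(\be_j)$ is minimal, ordered so that $\mu_1\leq\cdots\leq\mu_{n\rho}$. The leading coefficient vectors of the $(\be_j,Y^M\be_jB)$ are linearly independent over $\KK$. Indeed, a relation would allow us to lower the largest $\mu_j$ involved in it. Hence $\nu(\sum_jp_j\be_j)=\max_j(\deg_Yp_j+\mu_j)$ for $p_j\in\KK[Y]$.

For $N\geq0$ let $S_N=\{u\in\KK[Y]^{n\rho}:\nu(u)\leq N\}$. For large $N$ its dimension over $\KK$ is $\sum_j(N+1-\mu_j)$. On the other hand, for every $N$, a vector $u$ of degree at most $N$ lies in $S_N$ exactly when the coefficient of $Y^j$ in $uB$ vanishes for $N-M<j\leq N+c$. So $S_N$ is cut out in $\KK^{n\rho(N+1)}$ by $m\rho(M+c)$ linear equations, whose coefficients lie in $R$ and have degree at most $c$. Comparing dimensions gives $\sum_j\mu_j\leq m\rho(M+c)$. We put
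$$\Lambda_i:=\mu_{(i-1)\rho+1},\qquad\text{so that}\qquad\sum_{i=1}^n\Lambda_i\leq\frac1\rho\sum_{j=1}^{n\rho}\mu_j\leq m(M+c).$$

\smallskip

\noindent{\em Step 3: lowering the degree in the parameters.} Let $J=\lceil\sqrt M\rceil$, and let $\chi(E)=\binom{E+l}{l}$ be the dimension over $L$ of the space of elements of $R$ of degree at most $E$. Since $\chi(E+c)/\chi(E)=1+O(1/E)$, there is a positive integer $E=O(\sqrt M)$ such that
\begin{equation}\label{choice-E}
m\rho(M+c)\big(\chi(E+c)-\chi(E)\big)<(J+1)\chi(E).
\end{equation}
We construct $u_1,\ldots,u_n$, linearly independent over $\cF$, with
\begin{equation}\label{properties-u}
u_i\in R[Y]^{n\rho},\qquad\deg_Tu_i\leq E,\qquad\nu(u_i)\leq\Lambda_i+J.
\end{equation}
Suppose that $u_1,\ldots,u_{i-1}$ have been found. Their $\cF$-span $W$ has dimension $(i-1)\rho$ over $\KK(Y)$. So some $\be_j$ with $j\leq(i-1)\rho+1$ lies outside $W$. Put $N=\Lambda_i+J$. The vectors $\be_j,Y\be_j,\ldots,Y^J\be_j$ belong to $S_N$ and are linearly independent over $\KK$ modulo $W$. Therefore
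$$\sigma:=\dim_\KK S_N\quad\text{and}\quad\sigma':=\dim_\KK(S_N\cap W)\quad\text{satisfy}\quad\sigma-\sigma'\geq J+1.$$

Among the equations defining $S_N$ keep a maximal independent family. If it has $\tau$ members, then $\tau\leq m\rho(M+c)$ and there are $\sigma+\tau$ unknowns. The solutions whose coordinates lie in $R$ and have degree at most $E$ form an $L$-vector space. By (\ref{choice-E}) its dimension is at least
$$(\sigma+\tau)\chi(E)-\tau\chi(E+c)>(\sigma-J-1)\chi(E)\geq\sigma'\chi(E).$$
The space $S_N\cap W$ projects injectively onto a suitable set of $\sigma'$ coordinates. So those of these solutions which lie in $W$ form a space of dimension at most $\sigma'\chi(E)$ over $L$. Any solution outside this space can serve as $u_i$.

The determinant of $u_1,\ldots,u_n$ is a non-zero element of $\cF$, so these vectors are also independent over $\cS$.

\smallskip

\noindent{\em Step 4: specialization.} Let $\eta_k$ be the tuple of the $k$-th terms of the sequences $T_1,\ldots,T_l$, $b_1,\ldots,b_\rho$ and $\Delta^{-1}$. Then $h^+(\eta_k)=O(Q^k)$. Fix $i$, and write $u=u_i$ and $N=\Lambda_i+J$. By (\ref{properties-u}), for every place $v$ and all large $k$,
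\begin{equation}\label{size-u}
\log|u_k|_v\leq N\log^+|y^{Q^k}|_v+(E+1)\log^+|\eta_k|_v+c_v,
\end{equation}
where $c_v\geq0$ is independent of $k$ and vanishes for almost all $v$. The first term on the right is $NQ^k$ if $v=w$ and $0$ otherwise.

By (\ref{Xi-expansion}) we have $\Delta_ku_k\Xi=\sum_\iota f_\iota(y^{Q^k})(\Delta ua_\iota)_k$. So each entry of this vector has the form
$$\sum_{j=1}^\rho G_j(T_k,y^{Q^k})\,b_{j,k},$$
where the $G_j(T,Y)$ are entries of $uB$ and $T_k$ denotes the $k$-th term of the tuple $T$. Each $G_j$ is a polynomial in $T$ of degree at most $E+c$. Its coefficients are convergent series in $L((Y^{-1}))$, of degree at most $N-M$ because $\nu(u)\leq N$. It follows that
\begin{equation}\label{size-uXi}
MQ^k+\log|u_k\Xi|\leq NQ^k+(E+c+2)\log^+|\eta_k|+O_M(1).
\end{equation}
Inserting (\ref{size-u}) and (\ref{size-uXi}) in (\ref{hx-Xi}) gives
$$h_{MQ^k}(u_k)\leq(\Lambda_i+J)Q^k+(E+c+2)h^+(\eta_k)+O_M(1).$$
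As $J$ and $E$ are $O(\sqrt M)$, this implies (\ref{upper}) for large $k$.
\end{proof}

\subsection{Proof of Theorem D}

\begin{Theorem}\label{self-similar}
For $1\leq i\leq n$ and $x\geq0$ the limit
$$\ell_i(x):=\lim_{k\to\infty}Q^{-k}\lambda_i(xQ^k)$$
exists. The function $\ell_i$ is $1$-Lipschitz, $\ell_i(Qx)=Q\ell_i(x)$, and $\lambda_i(x)=\ell_i(x)+o(x)$ as $x\to\infty$. The integers of Proposition \ref{construction} satisfy $\Lambda_i=\ell_i(M)+O(\sqrt M)$.
\end{Theorem}

\begin{proof}
Fix $M$. The determinant of the vectors $u_i$ of Proposition \ref{construction} is a non-zero analytic sequence, so $u_{1,k},\ldots,u_{n,k}$ are linearly independent for all large $k$. Hence
$$\lambda_i(MQ^k)\leq(\Lambda_i+C\sqrt M)Q^k.$$
Combining Lemma \ref{hadamard} with these bounds for the indices other than $i$, and with $\sum_j\Lambda_j\leq mM+C$, we get
$$\lambda_i(MQ^k)\geq(\Lambda_i-nC\sqrt M)Q^k-O(1).$$
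So all limit points of $Q^{-k}\lambda_i(MQ^k)$ are equal to $\Lambda_i+O(\sqrt M)$.

Let $\operatorname{osc}(x)$ be the difference between the upper and the lower limit of $Q^{-k}\lambda_i(xQ^k)$. These functions of $x$ are all $1$-Lipschitz, so $\operatorname{osc}(x)=O(1+\sqrt x)$. On the other hand $\operatorname{osc}(x)=Q^{-j}\operatorname{osc}(Q^jx)$ for every $j\geq0$. Letting $j\to\infty$ gives $\operatorname{osc}(x)=0$, and the limit exists. By the Lipschitz property the convergence is uniform for $1\leq x\leq Q$, which gives $\lambda_i(x)=\ell_i(x)+o(x)$. The other assertions are now clear.
\end{proof}

\subsection{Regular sequences of approximations}
Suppose now that the entries of $\xi$ are linearly independent over $L$. For non-zero $u\in L^{1\times n}$ put $g(u)=\log|u|-\log|u\xi|$, so that
\begin{equation}\label{hx-g}
h_x(u)=h(u)+\max\{0,\;x-g(u)\}.
\end{equation}

\begin{Proposition}\label{regular}
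Let $1<\omega'<\omega$, and suppose that $\lambda_1(x)\leq x/\omega$ for arbitrarily large $x$. Then there are $\gamma>0$ and non-zero vectors $u_k\in L^{1\times n}$ such that, for all large $k$,
$$g(u_k)=\gamma Q^k+O(1),\qquad h(u_k)\leq g(u_k)/\omega'.$$
\end{Proposition}

\begin{proof}
By Theorem \ref{self-similar} we have $\Lambda_1+C\sqrt M\leq M/\omega+o(M)$ along an infinite sequence of integers $M$. Fix $M$ with $\Lambda_1+C\sqrt M\leq M/\omega'$, and let $u=(u_k)$ be the first vector given by Proposition \ref{construction}. With $x=MQ^k$ and $k$ large, (\ref{upper}) and (\ref{hx-g}) give
$$h(u_k)+\max\{0,\;x-g(u_k)\}\leq x/\omega'.$$
Since $\omega'>1$, this implies $h(u_k)\leq g(u_k)/\omega'$ both when $g(u_k)\geq x$ and when $g(u_k)<x$. Since $h(u_k)\geq0$, it also implies $g(u_k)\geq(1-1/\omega')x$.

The coordinates of $u$ are analytic sequences, not all zero. The sequence $(u_k\xi)$ is analytic, and it is non-zero because the entries of $\xi$ are independent over $L$. By (\ref{exact-size}), $g(u_k)=\gamma Q^k+O(1)$ for some $\gamma$. The lower bound for $g(u_k)$ shows that $\gamma>0$.
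\end{proof}

\section{Elimination}\label{section-elimination}

We now bound the quality of a regular sequence of approximations (Proposition \ref{criterion}), and deduce Theorems A and B. The induction is the one behind Philippon's criterion for algebraic independence \cite{PHI}, and Lemma \ref{bezout} is a form of the metric B\'ezout inequalities of \cite{PHI,NES}. We give full proofs, because we need positive characteristic and the exact constant.

Fix $\xi\in\CC_\infty^{n+1}$ with $\xi_0=1$ and $|\xi|=1$. For a non-zero form $P$ put
$$g(P):=\log|P|-\log|P(\xi)|\in[0,\infty].$$

\subsection{A metric B\'ezout inequality}
In the ring $\CC_\infty[u_1,\ldots,u_r]$ of \S\ref{chow} we take as variables $u_i(\xi),u_{i1},\ldots,u_{in}$, for $1\leq i\leq r$. This change of variables preserves the Gauss norm $|\cdot|$. For $x\geq0$, let $\|\cdot\|_x$ be the weighted Gauss norm in these variables given by
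$$\log\|u_i(\xi)\|_x=-x,\qquad\log\|u_{ij}\|_x=0\quad(j\geq1).$$
For a non-zero polynomial $\fF$ put $g_x(\fF):=\log|\fF|-\log\|\fF\|_x\geq0$. Both $h$ and $g_x$ are additive on products and vanish on non-zero constants of $L'$.

\begin{Lemma}\label{bezout}
Let $\fF$ be the Chow form of an irreducible variety $W$ of degree $D$, and suppose that $g_x(\fF)>0$. There is a real number $\rho$, with $g_x(\fF)/D\leq\rho\leq g_x(\fF)$, which has the following property. If $P$ is a form of degree $d$ over $L'$ with $g(P)<\rho$, then $P$ does not vanish identically on $W$, and $\fG=\operatorname{Res}(\fF,P)$ satisfies
\begin{align}
h(\fG)&\leq d\,h(\fF)+D\,h(P),\label{bezout1}\\
h(\fG)-g_x(\fG)&\leq d\,h(\fF)+D\,h(P)-\frac{g(P)}{\rho}\,g_x(\fF).\label{bezout2}
\end{align}
\end{Lemma}

\begin{proof}
Let $r-1=\dim W$. Extend $\|\cdot\|_x$ to an algebraic closure of $\CC_\infty(u_1,\ldots,u_{r-1})$, and then to polynomials in $u_r$ over this field, with the same weights as before. In (C2), scale the vectors $\alpha_j$ so that $\|\alpha_j\|_x=1$.

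We claim that $\|a\|_x=|\fF|$. By Gauss's lemma, $\|a\|_x$ is the norm of $\fF$ computed with the above weights on $u_1,\ldots,u_{r-1}$ and with no weights on $u_r$. Let $\fF^\circ$ be obtained from $\fF$ by setting $u_i(\xi)=0$ for all $i<r$. Then $|\fF^\circ|\leq\|a\|_x\leq|\fF|$. By (C1) we recover $\fF$ from $\fF^\circ$ by the substitution
$$u_i\longmapsto u_i-\frac{u_i(\xi)}{u_r(\xi)}\,u_r\qquad(i<r).$$
The rational functions substituted have Gauss norm at most $1$. So $|\fF|\leq|\fF^\circ|$, and the claim follows.

Put $\rho_j=-\log\|u_r(\alpha_j)\|_x$. The identity
$$u_r(\alpha_j)=\alpha_{j0}\,u_r(\xi)+\sum_{i=1}^n(\alpha_{ji}-\alpha_{j0}\xi_i)\,u_{ri}$$
shows that $\rho_j\geq0$ and $\log\|\alpha_j-\alpha_{j0}\xi\|_x\leq-\rho_j$. By the claim $\sum_j\rho_j=g_x(\fF)$, so $\rho:=\max_j\rho_j$ lies in the required interval. For a form $P$ of degree $d$ we get
\begin{equation}\label{taylor}
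\log\big\|P(\alpha_j)-\alpha_{j0}^dP(\xi)\big\|_x\leq\log|P|-\rho_j.
\end{equation}

Assume that $g(P)<\rho$. If $\rho_j=\rho$, then $\|\alpha_{j0}\|_x=1$ and (\ref{taylor}) shows that $P(\alpha_j)\neq0$. So $P$ does not vanish identically on $W$. For every $j$, (\ref{taylor}) gives
$$\log\|P(\alpha_j)\|_x\leq\log|P|-\min\{g(P),\rho_j\}\leq\log|P|-\frac{g(P)}{\rho}\,\rho_j.$$
Summing over $j$,
\begin{equation}\label{at-w}
\log\|\fG\|_x\leq d\log|\fF|+D\log|P|-\frac{g(P)}{\rho}\,g_x(\fF).
\end{equation}

Now let $v$ be any place. Extend the Gauss norm $|\cdot|_v$ to an algebraic closure of $L'(u_1,\ldots,u_{r-1})$ and rescale the $\alpha_j$ so that $|\alpha_j|_v=1$. Then $|a|_v=|\fF|_v$, whence
\begin{equation}\label{at-v}
\log|\fG|_v\leq d\log|\fF|_v+D\log|P|_v.
\end{equation}
The sum of (\ref{at-v}) over all $v$ is (\ref{bezout1}). Using (\ref{at-w}) at the place $w$ instead gives (\ref{bezout2}).
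\end{proof}

\subsection{A criterion}

\begin{Proposition}\label{criterion}
Let $V\subset\PP^n_L$ be irreducible, of dimension $s$ and degree $\delta$, and contain $\xi$. Let $\gamma,\omega>0$. Suppose that there are forms $P_k$ of degree $d$ over $L$ such that, for all large $k$,
$$g(P_k)=\gamma Q^k+O(1),\qquad h(P_k)\leq g(P_k)/\omega.$$
Then $\omega\leq\delta d^s(1+Q+\cdots+Q^s)$.
\end{Proposition}

\begin{proof}
Suppose the contrary. Define $\kappa_0=0$ and $\kappa_{j+1}=Qd\kappa_j+\delta d^j/\omega$. Then
$$\kappa_{j+1}=\delta d^j(1+Q+\cdots+Q^j)/\omega<1,\qquad0\leq j\leq s.$$
We prove the following by induction on $j\leq s$, all asymptotics being for $x\to\infty$.

\smallskip

$(*_j)$ {\em For each large $x$ there is an irreducible variety over $L'$, of dimension $s-j$ and degree at most $\delta d^j$, whose Chow form $\fF$ (which depends on $x$) satisfies $g_x(\fF)\to\infty$ and $h(\fF)\leq(\kappa_j+o(1))g_x(\fF)$.}

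\smallskip

For $j=0$ we take the reduced variety underlying $V$ over $L'$, which is irreducible of degree at most $\delta$. Its Chow form is independent of $x$. It vanishes when all the $u_i(\xi)$ vanish, so that $g_x(\fF)\geq x$.

Assume $(*_j)$, and let $D$ be the degree of the variety. The number $\rho$ of Lemma \ref{bezout} tends to infinity. Let $k$ be the largest index with $g(P_k)<\rho$. Then $k\to\infty$ and $g(P_{k+1})\geq\rho$, so $g(P_k)/\rho\geq1/Q-o(1)$. Put
$$\fG=\operatorname{Res}(\fF,P_k),\qquad h'=d\,h(\fF)+D\,h(P_k),\qquad g'=\frac{g(P_k)}{\rho}\,g_x(\fF).$$
We have $g_x(\fF)\leq(Q+o(1))g'$. We also have $g(P_k)\leq g'$, because $\rho\leq g_x(\fF)$. Therefore $g'\to\infty$ and
$$h'\leq\big(Qd\kappa_j+\delta d^j/\omega+o(1)\big)g'=(\kappa_{j+1}+o(1))g'.$$
In particular $g'-h'\to\infty$. Lemma \ref{bezout} gives
\begin{equation}\label{after-cut}
0\leq h(\fG)\leq h',\qquad g_x(\fG)\geq h(\fG)+g'-h'.
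\end{equation}

Suppose that $j<s$. By (\ref{after-cut}), $\Gamma:=g_x(\fG)$ tends to infinity and
$$\frac{h(\fG)}{\Gamma}\leq\frac{h(\fG)}{h(\fG)+g'-h'}\leq\frac{h'}{g'}\leq\kappa_{j+1}+o(1).$$
By (C3), $\fG$ is a product of at most $\delta d^{j+1}$ Chow forms $\fG_i$ of irreducible varieties, of dimension $s-j-1$ and degree at most $\delta d^{j+1}$. By additivity,
$$\sum_i\big(h(\fG_i)+\sqrt\Gamma\big)\leq(\kappa_{j+1}+o(1))\sum_ig_x(\fG_i).$$
So $h(\fG_i)+\sqrt\Gamma\leq(\kappa_{j+1}+o(1))g_x(\fG_i)$ for at least one $i$. This factor satisfies $(*_{j+1})$, which completes the induction.

Finally take $j=s$. Then $\fG$ is a non-zero constant, so $h(\fG)=g_x(\fG)=0$. This contradicts (\ref{after-cut}), since $g'-h'\to\infty$.
\end{proof}

\subsection{Proof of Theorems A and B}\label{proof-AB}

\begin{proof}[Proof of Theorem A]
After permuting the coordinates and dividing by one of them, we may assume that $\xi_0=1$ and $|\xi|=1$. Put $\omega_0=\delta d^s(1+Q+\cdots+Q^s)\geq1$ and $\omega=\omega_0+\varepsilon$. If the theorem fails, there is a sequence of forms $P$ of degree $d$ with $P(\xi)\neq0$ and $g(P)-\omega h(P)\to\infty$.

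Choose monomials of degree $d$ whose values at $\xi$ are a basis of the $L$-vector space spanned by the values of all such monomials. Let $\eta$ be the column of these basis values. We apply \S\ref{section-minima} to $\eta$. For each $P$ there is a unique row $u$ over $L$ with $P(\xi)=u\eta$. It depends linearly on $P$, so $\log|u|_v\leq\log|P|_v+c_v$, with constants $c_v\geq0$ which vanish for almost all $v$. Taking $x=g(P)$ in (\ref{def-hx}), we find
$$\lambda_1(x)\leq h_x(u)\leq h(P)+O(1)\leq x/\omega$$
for all but finitely many terms of our sequence. These values of $x$ tend to infinity.

Proposition \ref{regular}, with $\omega'=\omega_0+\varepsilon/2$, now provides rows $u_k$. Let $P_k$ be the linear combination of the chosen monomials with coefficient vector $u_k$. Then $g(P_k)=\gamma Q^k+O(1)$ with $\gamma>0$, and $h(P_k)\leq g(P_k)/\omega'$. Proposition \ref{criterion} gives $\omega'\leq\omega_0$, a contradiction.
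\end{proof}

\begin{proof}[Proof of Theorem B]
Put $\kappa=[L:K]/[L_w:K_\infty]$. With our normalization of the absolute values of $L$, a non-zero $P\in A[X]$ satisfies $H(P)\leq|P|^\kappa$. If $\deg P\leq d$, we homogenize $P$ in degree $d$ and apply Theorem A to the point $(1,\xi)$ of $\PP^1$. This gives
$$P(\xi)=0\qquad\text{or}\qquad|P(\xi)|\geq c\,|P|^{1-\kappa((Q+1)d+\varepsilon)}.$$
Hence $w_d(\xi)\leq\kappa(Q+1)d-1$. Every period lies in some $\cP(L,F)$, so every transcendental period is an $S$-number.
\end{proof}

\section{Application to multiple zeta values and other examples}

From now on $L=K$. We compute $Q$ for multiple zeta values and for algebraic series, and then we test the constant of Theorem A on two families of examples.

\subsection{Proof of Theorem C}
Fix a root $\vartheta$ of $\vartheta^{q-1}=-\theta$, and put $F_0=K_\infty(\vartheta)$. This Galois extension of $K_\infty$ is totally ramified, so $Q=q$. The function
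$$\Omega=\vartheta^{-q}\prod_{i\geq1}\big(1-t/\theta^{q^i}\big)\in\TT^\times\cap F_0[[t]]$$
satisfies $\Omega=(t-\theta^q)\Omega^{(1)}$, and $\widetilde\pi=-1/\Omega(\theta)$ (see \cite{ABP}). In particular $\Omega^{(i)}(\theta)=\Omega(\theta)/l_i$.

\begin{Proposition}\label{mzv-field}
We have $\cZ\subset\cP(K,F_0)$.
\end{Proposition}

\begin{proof}
The $t$-motive $(t-\theta,\Omega)$ gives $\widetilde\pi$. For the other generators we use the $t$-motives of Anderson--Thakur \cite{AT2} and Chang \cite{CHA}, written so as to display their splitting field.

Let $H_1,\ldots,H_r\in K[t]$ satisfy $|H_j|<|\theta|^{n_jq/(q-1)}$, and put $\sigma_j=n_{j+1}+\cdots+n_r$. We index rows and columns by $0,\ldots,r$. Let $D$ be diagonal with entries $\Omega^{\sigma_j}$, and let $N$ have the entries $N_{j,j-1}=\Omega^{n_j}H_j$ and zeros elsewhere. The Gauss norm of $N$ is less than $1$. So the product
$$\Psi:=D\,(1+N)(1+N^{(1)})(1+N^{(2)})\cdots$$
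converges in $\GL_{r+1}(\TT)$, and its Taylor coefficients lie in $F_0$. We have $\Psi=\Phi^{(1)}\Psi^{(1)}$ with $\Phi^{(1)}=D(1+N)(D^{(1)})^{-1}$. This matrix has diagonal entries $(t-\theta^q)^{\sigma_j}$, subdiagonal entries $H_j(t-\theta^q)^{\sigma_{j-1}}$, and no other non-zero entry. So $(\Phi,\Psi)$ is a $t$-motive defined over $K$, and $\cP(K,F_0)$ contains
$$\frac{\Psi_{r,0}(\theta)}{\Psi_{0,0}(\theta)}=\sum_{i_1>\cdots>i_r\geq0}\frac{H_1^{(i_1)}(\theta)\cdots H_r^{(i_r)}(\theta)}{l_{i_1}^{n_1}\cdots l_{i_r}^{n_r}}.$$

The choice $H_j=\alpha_j$ gives the multiple polylogarithms. By Anderson and Thakur \cite[\S3.7]{AT1}, for every $n\geq1$ there are $H\in A[t]$ with $|H|<|\theta|^{nq/(q-1)}$ and a non-zero $\Gamma_n\in A$ such that
$$\frac{H^{(i)}(\theta)}{l_i^n}=\Gamma_n\sum_{a\text{ monic},\ \deg a=i}a^{-n},\qquad i\geq0.$$
These polynomials give the multiple zeta values.
\end{proof}

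The inequality of Theorem C is now Theorem A for the point $(1,\xi_1,\ldots,\xi_s)$ of $V=\PP^s$, since $H(P)\leq|P|$ when $P$ has coefficients in $A$. The last assertion of Theorem C follows because all multiple zeta values are transcendental, by Chang \cite{CHA}.

\subsection{Algebraic series}
Upper bounds for the irrationality exponent of an algebraic series have been given in terms of its degree and of deformation data \cite{KTV}, or in terms of an automaton generating it \cite{FIR}. The next bound uses only the behaviour of the series at infinity.

\begin{Corollary}\label{algebraic}
Let $\alpha\in K_\infty\setminus K$ be algebraic over $K$. Suppose that its minimal polynomial splits in a finite Galois extension $F/K_\infty$ with residue field $\FF_Q$. Then the irrationality exponent of $\alpha$ is at most $Q+1$.
\end{Corollary}

\begin{proof}
The element $\alpha$ is separable over $K$, as $K_\infty/K$ is separable. Let $K'\subset F$ be the Galois closure of $K(\alpha)$, and let $(\beta_i)$ be a basis of $K'/K$. The constant matrix $\Psi=(\sigma\beta_i)_{i,\sigma}$, with $\sigma\in\operatorname{Gal}(K'/K)$, is invertible. The $\beta_i^q$ also form a basis of $K'/K$, so $\Psi(\Psi^{(1)})^{-1}$ has entries in $K$. Thus $\Psi$ defines a $t$-motive over $K$, and $K'\subset\cP(K,F)$. We conclude by Theorem B with $d=1$.
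\end{proof}

\subsection{Sharpness}\label{sharpness}

\subsubsection*{Linear forms in polylogarithms}

\begin{Proposition}
Let $s\geq1$ and $d=1$. Theorem C becomes false if $1+q+\cdots+q^s$ is replaced by a number smaller than $q^s$.
\end{Proposition}

\begin{proof}
Take $n\geq s$ and $\xi_{j+1}=\Li_n(\theta^j)$ for $0\leq j<s$. Write
$$R_k(X)=\prod_{i=k+1}^{k+s-1}(X-\theta^{q^i})=\sum_{j<s}c_{j,k}X^j,\qquad\text{so that}\qquad\sum_{j<s}c_{j,k}\,\xi_{j+1}=\sum_{i\geq0}\frac{R_k(\theta^{q^i})}{l_i^n}.$$
The polynomial
$$P_k=l_k^n\Big(\sum_{j<s}c_{j,k}X_{j+1}-\sum_{i\leq k}R_k(\theta^{q^i})\,l_i^{-n}\Big)$$
has coefficients in $A$. Its value at $(\xi_1,\ldots,\xi_s)$ is $l_k^n\sum_{i\geq k+s}R_k(\theta^{q^i})l_i^{-n}$, and the first term of this sum strictly dominates the others. Since $\log|l_k|=(q^{k+1}-q)/(q-1)$, we obtain
$$\log|P_k|=n\log|l_k|+O(q^k),\qquad\log|P_k(\xi_1,\ldots,\xi_s)|=n\big(\log|l_k|-\log|l_{k+s}|\big)+O(q^k),$$
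with implied constants independent of $n$. For large $k$ the ratio of the second quantity to the first is $1-q^s+O(1/n)$. It remains to take $n$ large.
\end{proof}

\subsubsection*{A period with exponent $q+1$}
Put $[j]=\theta^{q^j}-\theta$.

\begin{Proposition}
Let $q>3$. The continued fraction
$$\xi=[1]-\cfrac{1}{[2]-\cfrac{1}{[3]-\cdots}}$$
is transcendental and has irrationality exponent $q+1$. It belongs to $\cP(K,F)$ for a totally ramified extension $F/K_\infty$.
\end{Proposition}

\begin{proof}
The denominators of the convergents have degrees $q^2+\cdots+q^j$. The ratio of two consecutive degrees tends to $q$, so the irrationality exponent is $q+1$.

We next construct the $t$-motive. The map $\phi\mapsto\theta-t-1/\phi^{(1)}$ is a contraction of $\theta+\FF_q[t][[\theta^{-1}]]\subset\TT$. Let $\phi$ be its fixed point, choose $\varpi$ with $\varpi^{q-1}=\theta^{-1}$, and put $f=\varpi\prod_{j\geq0}(\phi/\theta)^{(j)}\in\TT^\times$. Then $f=\phi f^{(1)}$, so that
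\begin{equation}\label{order-two}
f=(\theta-t)f^{(1)}-f^{(2)}.
\end{equation}
Solving coefficient by coefficient, choose $\psi\in\TT$ with $\psi^{(1)}-\psi=1/(ff^{(1)})$, and put $\tilde f=f\psi$. Then $f\tilde f^{(1)}-f^{(1)}\tilde f=1$. Subtracting from this identity its twist shows that $\tilde f$ also satisfies (\ref{order-two}). We obtain a $t$-motive defined over $K$, with
$$\Phi^{(1)}=\begin{pmatrix}\theta-t&-1\\1&0\end{pmatrix},\qquad\Psi=\begin{pmatrix}f&\tilde f\\f^{(1)}&\tilde f^{(1)}\end{pmatrix}.$$

Its splitting field $F$ lies in the extension of $\FF_q((\varpi))$ generated by the Taylor coefficients of $\psi$. This is an elementary abelian $p$-extension. Each of its subextensions of degree $p$ is given by an equation $X^p-X=b$, with $b$ in the $\FF_q$-span of the Taylor coefficients of $1/(ff^{(1)})$. Such a $b$ lies in $\varpi^{-q-1}\FF_q[[\varpi^{q-1}]]$, so its constant term is zero because $q>3$. If the subextension were unramified, we would have $b=b_0+a^p-a$, with $a\in\FF_q((\varpi))$ and $b_0\in\FF_q$ of non-zero trace over $\FF_p$. Taking the trace of the constant term shows that this is impossible. Hence $F/K_\infty$ is totally ramified.

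The numbers $x_j=f^{(j)}(\theta)$ satisfy $x_2=-x_0$, and $x_j=[j]x_{j+1}-x_{j+2}$ for $j\geq1$. For large $j$ we have $|x_j|=|\varpi|^{q^j}$. By descending induction, $|x_j|>|x_{j+1}|>0$ for all $j\geq1$. It follows that $\xi=x_1/x_2=-f^{(1)}(\theta)/f(\theta)$, which belongs to $\cP(K,F)$.

Suppose finally that $\xi$ is algebraic. By \cite[Theorem 3.1.1]{ABP}, every $\Kbar$-linear relation among the entries of a column of $\Psi(\theta)$ is the specialization of a $\Kbar[t]$-linear relation among the entries of the same column of $\Psi$. So $\phi=f/f^{(1)}$ is a quotient $U_1/U_2$ of coprime polynomials in $\Kbar[t]$. Both sides of
$$\frac{U_1}{U_2}=\frac{(\theta-t)U_1^{(1)}-U_2^{(1)}}{U_1^{(1)}}$$
are in lowest terms. The denominators give $\deg U_2=\deg U_1$, and the numerators then give $\deg U_1=\deg U_1+1$, which is absurd.
\end{proof}

\end{document}
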